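\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ms}{\overline{\mathcal M}_{g,n}}
\newcommand{\Sy}{\mathsf S}
\newcommand{\mm}{\mathsf m}
\newcommand{\VV}{\mathsf V}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\DR}{\mathrm{DR}}
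\newcommand{\Div}{\mathrm{Div}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\bx}[1]{^{\boxtimes #1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}

\title[Double ramification and 3d mirror symmetry]{The $K$-theoretic double ramification class and 3d mirror symmetry over the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove 3d mirror symmetry for smooth hypertoric varieties in every genus, as an identity of quasimap classes in the $K$-theory of the moduli stack of stable curves. The identity holds over any family of nodal curves equipped with line bundles. It implies that the quasimap classes are rational in the K\"ahler parameters and invariant under flops. The $K$-theoretic logarithmic double ramification class is a residue of these rational functions.
\end{abstract}

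\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\pi\colon C\to S$ be a family of nodal curves and $F$ a line bundle of total degree zero on $C$, for instance $\OO(\sum m_ip_i)$ on the universal curve over $\Ms$. The double ramification class is the virtual class of the locus in $S$ over which $F$ is trivial. Janda, Pandharipande, Pixton and Zvonkine computed it in the Chow ring \cite{JPPZ}, and its logarithmic refinement was computed in \cite{HMPPS,CH}.

Amini, Chou, Herr, Holmes, Huq-Kuruvilla and Lee \cite{ACHHHL} lifted the logarithmic class to $K$-theory. They pass to a log alteration of $S$ and replace $(C,F)$ by its representative in a compactified Jacobian. This makes $F$ \emph{small}: a nonzero section of $F$ on a geometric fiber vanishes nowhere. Their class is then $\DR(F)=\tilde G(R\pi_*F)$ for an explicit operator $\tilde G$ \cite[Theorem 1.8]{ACHHHL}. This operator is a sum of residues at roots of unity $\zeta$ (Lemma \ref{lem:G}):
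\begin{equation}\label{eq:DRres}
\DR(F)=\Res\ \Sym^\bullet\!\big(t^{-1}(R\pi_*F)^\vee\big),\qquad
\Res f:=\sum_{\zeta}\Res_{t=\zeta}f\,\frac{dt}{t}.
\end{equation}

The function under the residue is the partition function of a free field in a three-dimensional gauge theory on $C\times S^1$. Such theories and their mirror symmetry are among the reasons given in \cite[\S1.6]{ACHHHL} for working in $K$-theory. Three-dimensional mirror symmetry \cite{IS} predicts that an equivariant parameter like $t$ can be traded for a variable counting degrees of curves in a dual space. We prove this over the whole moduli space of curves, for all smooth hypertoric varieties.

\subsection{Quasimap classes}\label{ss:introqm}

Let $\Lambda\subseteq\ZZ^N$ be a sublattice of rank $k$. A subset $B\subseteq\{1,\dots,N\}$ is a \emph{basis} if the projection $\Lambda_\QQ\to\QQ^B$ is bijective. We assume that $\Lambda$ is \emph{unimodular}, meaning that $\Lambda\to\ZZ^B$ is bijective for every basis. Then $\Lambda^\perp$ is unimodular, and its bases are the complements $B^c$. Fix $\theta,\xi\in\RR^N$, each with $\QQ$-linearly independent coordinates. The symplectic reductions
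\[
X=T^*\CC^N/\!\!/\!\!/_{\theta}\,(\Lambda\otimes\Gm),\qquad
X^!=T^*\CC^N/\!\!/\!\!/_{\xi}\,(\Lambda^\perp\otimes\Gm)
\]
are \emph{Gale dual} smooth hypertoric varieties. For example, $T^*\PP^{N-1}$ is dual to the resolved $A_{N-1}$ surface singularity.

Give $C$ a set $R$ of ordinary markings and a set $\Sigma$ of \emph{light} markings, at which base points are allowed. Choose line bundles $A_1,\dots,A_N$, $Z_1,\dots,Z_N$ and $H$ on $C$, with equivariant weights $a_j$, $z_j$ and $\hbar$. Define $H^!$ by
\begin{equation}\label{eq:HH}
H\otimes H^!=\omega_{C/S}(\Sigma+R).
\end{equation}
We twist $X$ by $A$ and $H$, and push the virtual structure sheaves of its quasimap spaces forward to $S$, weighted by a Deligne pairing with $Z$. The result is a series $\Omega_X$ in $z$, whose coefficients are rational functions of $a$ and $\hbar$ with values in $K(S)$. Exchanging $A$ with $Z$ and $H$ with $H^!$ gives a series $\Omega_{X^!}$ in $a$. See Definition \ref{def:Omega}.

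An ordinary marking carries a class $\gamma\in K(X)$. A light marking carries a polynomial $\tau$ in the tautological line bundles $x_1,\dots,x_N$. We take $\tau$ in the \emph{window} $\mathcal W$ of polynomials over $\QQ(\hbar)$ of degree at most one in each variable. On $X^!$ we use the dual tautological bundles $v_1,\dots,v_N$, and we define $\tau\mapsto\tau^!$ linearly by
\begin{equation}\label{eq:shriek}
\Big(\prod_{j\in J}x_j\Big)^!=(1-\hbar^{-1})^{k-N}\prod_{j\in J}(1-v_j)\prod_{j\notin J}(1-v_j/\hbar).
\end{equation}

\subsection{Mirror symmetry}

\begin{theorem}[=Theorem \ref{thm:mirror}]\label{intro:mirror}
After extension of scalars, $K(X)$ and $K(X^!)$ have bases $\{\gamma_B\}$ and $\{\gamma_B^!\}$ with the following property. For every family of nodal curves, all line bundles $A,Z,H$ and all window insertions $\tau$,
\[
\pair{A,Z}\cdot\Omega_X(\tau;\gamma_{B_1},\dots,\gamma_{B_n})
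=\Omega_{X^!}(\tau^!;\gamma^!_{B_1},\dots,\gamma^!_{B_n})
\]
as series in $a,z,\hbar$ with coefficients in $K(S)$. Here $\pair{A,Z}$ is the product of the Deligne pairings $\pair{A_j,Z_j}$.
\end{theorem}

The main case is $S=\Ms$ with $\Sigma=\emptyset$ and $A,Z,H$ trivial. The left side is then the genus $g$ quantum $K$-theory class of $X$, defined with the stable quasimaps of \cite{CKM} and a determinantal twist. The right side is the $\omega_{\log}$-twisted theory of $X^!$. The equality holds in the $K$-theory of the stack, so it sees the automorphisms of curves and implies the equality of all holomorphic Euler characteristics against classes from $\Ms$.

\begin{remark}
For the domain $\PP^1$, enumerative 3d mirror symmetry was formulated by Aganagic and Okounkov \cite{AO1}. It was proved by Smirnov and Zhou for hypertoric varieties \cite{SZ}, by Dinkins for cotangent bundles of full flag varieties \cite{Di}, and by Botta and Dinkins for bow varieties of finite type $A$ \cite{BD}. Ruan, Wen and Zhou proved a toric version \cite{RWZ}. For a fixed smooth curve of any genus, Theorem \ref{intro:mirror} is the abelian case of a prediction of Bullimore, Ferrari and Kim \cite[\S6]{BFK}, up to the normalization of the twist; see also \cite{CK}. We know of no published result of this kind for curves which vary and degenerate.
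\end{remark}

\subsection{Rationality and flops}

\begin{theorem}[=Theorem \ref{thm:rational}]\label{intro:rational}
Let $\Sigma=R=\emptyset$. Then $\Omega_X$ is the expansion of a rational function of $a,z,\hbar$ with coefficients in $K(S)$. This function does not depend on the stability condition $\theta$.
\end{theorem}

As for double ramification classes, markings can be recorded in the line bundles. Replacing $Z_j$ by $Z_j(-mp)$ inserts $x_j^m$ at a section $p$, so the theorem covers all tautological insertions. For the domain $\PP^1$, rationality theorems for quiver varieties are due to Smirnov \cite{Sm} and Zhu \cite{Zh}. In Gromov--Witten theory, invariance under simple flops in all genera is due to Iwao, Lee, Lin and Wang \cite{ILLW}.

\subsection{Double ramification classes as residues}

The poles of $\Omega_X$ in $z$ are indexed by the circuits $\beta$ of $\Lambda$. Deleting the coordinates in the support of $\beta$ gives a smaller hypertoric variety $X'$.

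\begin{theorem}[=Theorem \ref{thm:residue}]\label{intro:residue}
Let $\Sigma=R=\emptyset$, normalize the circuit $\beta$ as in Situation \ref{sit:circuit}, and put $t=z^\beta$. If $F=\bigotimes Z_j^{\beta_j}$ is small, then
\[
\Res\,\Omega_X=\DR(F)\cdot\lambda_{-1}\big((R\pi_*H)^\vee\big)\cdot\Omega_{X'}.
\]
\end{theorem}

For $X=T^*\PP^{N-1}$ we have $\Omega_{X'}=1$. Thus, for every $N$, the logarithmic double ramification class is the residue of the quantum $K$-theory of $T^*\PP^{N-1}$ in its K\"ahler parameter, up to an invertible factor.

\subsection{Novelties and challenges}

Kapustin and Strassler \cite{KaS} explain abelian mirror symmetry by applying one Fourier transform to each of the $N$ coordinates. We use their idea. Carrying it over the boundary of $\Ms$ raises three difficulties.

\begin{enumerate}
\item The Picard space of a nodal degeneration is neither separated nor of finite type, so we cannot integrate over it. We perform the Fourier transform at each torus fixed point instead, on spaces of divisors (\S\ref{s:local}).
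\item At a node, a fixed quasimap can travel between fixed points along a chain of rational curves. The chains in $X$ and in $X^!$ do not correspond to each other. We avoid computing their contribution. As in Givental's higher genus formula \cite{Gi}, we package it into one edge term (\S\ref{s:nodes}). A rigidity argument in the style of \cite{Ok,AO2} then shows that the fixed point terms determine the edge term (\S\ref{s:rigid}).
\item An automorphism of a curve can exchange the branches of a node. The edge term therefore has a component which has no counterpart in Chow groups. The same rigidity argument determines it.
\end{enumerate}

We do not treat nonabelian gauge groups, hypertoric orbifolds, or torsion in $K(S)$.

\subsection{Background and conventions}

We work over $\CC$. All $K$-groups have rational coefficients and are equivariant for the torus $\TT$ with characters $a_j,z_j,\hbar$. We use virtual pullback \cite{Qu} and virtual localization \cite{GP,KiS}. The latter says that $\OO^\vir$ is the pushforward from the fixed locus of $\OO^\vir/\lambda_{-1}(N^{\vir\,\vee})$, once the denominators are inverted.

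Put $\Sy(V)=1/\lambda_{-1}(V)$ and $\delta(V)=(-1)^{\rk V}\det V$. For a class $F$ on a family of curves, write $[F]=R\pi_*F$. For line bundles $L$ and $M$ on the family,
\begin{equation}\label{eq:basic}
\Sy(V^\vee)=\delta(V)\,\Sy(V),\qquad [\omega L^{-1}]=-[L]^\vee,\qquad \pair{L,M}=\delta[(L-1)(M-1)].
\end{equation}
The Deligne pairing $\pair{L,M}$ is symmetric and bimultiplicative, and $\pair{\OO(D),M}$ is the norm of $M|_D$. If $L$ and $M$ have weights $w$ and $w'$, the pairing has weight $w^{\deg M}w'^{\,\deg L}$. For $N$-tuples we put $\pair{L,M}=\bigotimes_j\pair{L_j,M_j}$.

If $\Gamma\to S$ is finite \'etale and $V\in K(\Gamma)$, then $V\bx\Gamma\in K(S)$ is the product of $V$ over the fibers. Appendix \ref{app} recalls its properties.

\subsection{Glossary of notation}\mbox{}

\begin{center}
\begin{tabular}{lll}
\textbf{Notation}&\textbf{Meaning}&\textbf{Where introduced}\\ \hline
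$\mathcal B$, $\theta^B$, $\xi^B$&Set of bases and their sign vectors&\S\ref{ss:gale}\\
$Q_d$, $\VV$&Quasimap space and the bundle it is proper over&\S\ref{ss:qm}\\
$K\{X\}$, $\widehat K$&Rings of series&\S\ref{ss:classes}\\
$\int_L^\pm$, $\int_M^\pm$&Sums over effective divisors&\S\ref{ss:fourier}\\
$\Omega_B$&Local class at a fixed point&\S\ref{ss:localclass}\\
$E$, $\Pi_B$&Edge and leg terms&Proposition \ref{prop:graph}
\end{tabular}
\end{center}

\section{Quasimaps to hypertoric varieties}

\subsection{Gale duality}\label{ss:gale}

We recall some standard facts; see \cite{HS} and \cite[\S2]{SZ}. Write $\varphi_j,\psi_j$ for the coordinates on $T^*\CC^N$ and $G=\Lambda\otimes\Gm$. The zero fiber $\mu^{-1}(0)$ of the moment map is the complete intersection defined by $(\varphi_j\psi_j)_j\in\Lambda^\perp_\CC$.

Let $\mathcal B$ be the set of bases. For $B\in\mathcal B$, let $\theta^B$ be the vector in $\theta+\Lambda_\RR^\perp$ supported on $B$, and $\xi^B$ the vector in $\xi+\Lambda_\RR$ supported on $B^c$. Let $\beta^i\in\Lambda$ and $\alpha^j\in\Lambda^\perp$ lift the unit vectors of $\ZZ^B$ and $\ZZ^{B^c}$. Then
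\[
\theta^B_i=\theta\cdot\beta^i\neq0\quad(i\in B),\qquad \xi_j^B=\xi\cdot\alpha^j\ne0\quad(j\notin B).
\]
The \emph{$B$-coordinates} are the $\varphi_i$ with $\theta_i^B>0$ and the $\psi_i$ with $\theta_i^B<0$. A point is stable if and only if, for some $B$, all its $B$-coordinates are nonzero.

The torus $\TT$ scales the $\varphi_j$-axis by $a_j$ and the $\psi_j$-axis by $\hbar/a_j$. It has one fixed point in $X$ for each basis, at which all but the $B$-coordinates vanish. We also write $B$ for this point, and for the point of $X^!$ attached to $B^c$.

A \emph{circuit} of a lattice is a primitive vector of minimal support. In a unimodular lattice its entries are $0,\pm1$, and we let $n(\alpha)$ be the number of entries of $\alpha$ equal to $-1$. The $G$-invariant functions are generated by the $\varphi_j\psi_j$ and the monomials
\[
f_\alpha=\prod_{\alpha_j=1}\varphi_j\prod_{\alpha_j=-1}\psi_j,\qquad \alpha\text{ a circuit of }\Lambda^\perp .
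\]
The variety $X$ is projective over the spectrum of the invariants.

\subsection{Quasimaps}\label{ss:qm}

\begin{situation}\label{sit}
Let $S$ be a smooth separated Deligne--Mumford stack with quasiprojective coarse space. Let $C\to S$ be a projective family of nodal curves, not necessarily connected. Let $\Sigma$ and $R$ be disjoint divisors in the smooth locus, finite \'etale over $S$. Fix line bundles $A_j,Z_j,H$ on $C$ of weights $a_j,z_j,\hbar$, and define $H^!$ by \eqref{eq:HH}.
\end{situation}

An \emph{expansion} $C'\to C$ inserts chains of rational curves, called bubbles, at nodes and at points of $R$. A point of $R$ moves to the last bubble of its chain. The stack $\mathfrak E$ of expansions is flat over $S$ and a local complete intersection: over a node with smoothing parameter $t$, it is given by $t=t_0\cdots t_l$. We suppress pullbacks to $C'$. They preserve $[\,\cdot\,]$, Deligne pairings and \eqref{eq:HH}.

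A $G$-torsor on $C'$ gives a tuple of line bundles $P=(P_j)$. If $P^!$ comes in the same way from a torsor for $\Lambda^\perp\otimes\Gm$, bimultiplicativity shows that $\pair{P,P^!}$ is trivial.

\begin{definition}
A \emph{quasimap} to $X$ consists of an expansion $C'$, a $G$-torsor on $C'$, and sections
\[
\varphi_j\in H^0(C',L_j),\qquad\psi_j\in H^0(C',HL_j^{-1}),\qquad L_j:=A_jP_j,
\]
satisfying the moment map equation. We require stability at the generic points, at the nodes and along $R$. We also require $\theta\cdot\deg P>0$ on each bubble. Let $Q_d$ be the stack of quasimaps with $\deg P=d\in\Lambda$.
\end{definition}

The generating invariants are sections of the line bundles $H$ and $A^\alpha H^{n(\alpha)}$ on $C$. For each generator, with line bundle $F$, represent $R\pi_*F$ by a map of vector bundles $V_F\to V'_F$. Let $\VV$ be the direct sum of the $V_F$. The invariants give a map $Q_d\to\VV$.

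Call a subset of $\ZZ^N$ \emph{$\theta$-bounded} if it has finitely many elements in each half-space $\theta\cdot d\le c$.

\begin{proposition}\label{prop:foundations}
The degrees which occur form a $\theta$-bounded set. Each $Q_d$ is a Deligne--Mumford stack, proper over $\VV$. It has a perfect obstruction theory over $\mathfrak E$, and its virtual tangent class over $S$ is
\begin{equation}\label{eq:Tvir}
T_{\mathfrak E/S}+\Big[\sum_j(L_j+HL_j^{-1})-k(1+H)\Big].
\end{equation}
\end{proposition}

\begin{proof}
On each component of $C'$, the $B$-coordinates are nonzero sections for some $B$. Their degrees determine $\deg P$ on that component, and up to a constant $\theta\cdot\deg P$ is the sum of these degrees weighted by $|\theta_i^B|$. This gives the first claim. It also bounds the multidegrees and the number of bubbles in $Q_d$.

For trivial $A$ and $H$, the remaining claims are proved in \cite[\S4]{CKM} for any affine complete intersection with a smooth stable locus on which the group acts freely. That proof is unaffected by twisting. In the valuative criterion, the invariants extend over the special fiber by assumption. The generic quasimap is therefore a section of a projective scheme over $C$, and it has a limit as a stable map. One then contracts the rational tails to base points, which is a local construction on $C$. The obstruction theory is $R\pi_*$ of the tangent complex of $[\mu^{-1}(0)/G]$. It has amplitude $[0,1]$ because the generic points of $C'$ are stable.
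\end{proof}

Quasimaps to $X^!$ are defined with $(\Lambda^\perp,\xi,Z,H^!)$ in place of $(\Lambda,\theta,A,H)$. We write $Q_d^!$ and $\VV^!$ for the spaces, and $M_j=Z_jP_j^!$ for the line bundles.

\subsection{The quasimap classes}\label{ss:classes}

For a ring $K$, let $K\{X\}$ be the ring of formal sums
\[
\sum c_{\alpha\beta}\,a^\alpha z^{-\beta},\qquad c_{\alpha\beta}\in K((\hbar)),
\]
in which the $\beta$ form a $\theta$-bounded set and, for each $\beta$, the $\alpha$ form a $\xi$-bounded set. Define $K\{X^!\}$ by reversing the order of the two conditions. In the intersection $\widehat K$ of these rings, all the $\beta$ form a $\theta$-bounded set and all the $\alpha$ form a $\xi$-bounded set.

Call $a^\alpha\hbar^m$ \emph{positive} if $\xi\cdot\alpha>0$, or if $\alpha=0$ and $m>0$. Call $z^{-\beta}\hbar^m$ positive if $\theta\cdot\beta>0$. If $V$ has positive weights, we expand $\Sy(V)$ as $\sum\Sym^iV$, and we expand $\Sy(V^\vee)$ by \eqref{eq:basic}.

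To evaluate a series at a point of the curve, we substitute the fibers of $A_j,Z_j,H,L_j,M_j^{-1}$ for $a_j,z_j,\hbar,x_j,v_j$. By \eqref{eq:HH}, the fiber of $H^!$ along $\Sigma+R$ is $\hbar^{-1}$.

\begin{definition}\label{def:Omega}
Suppose that $R$ is a union of sections $r$. Let $\tau$ be a locally constant function $\Sigma\to\mathcal W$, and let the $\gamma_r$ be classes on $X$, respectively on $X^!$. Writing $p$ for maps to $S$, put
\begin{align*}
\Omega_X(\tau;\gamma)&=\sum_dp_*\Big(\OO^\vir_{Q_d}\cdot\delta\big[k-\textstyle\sum L_j\big]\cdot\pair{L,Z}^{-1}\cdot\tau(x)\bx\Sigma\displaystyle\prod_r\mathrm{ev}_r^*\gamma_r\Big),\\
\Omega_{X^!}(\tau;\gamma)&=\sum_dp_*\Big(\OO^\vir_{Q^!_d}\cdot\delta\big[H^!(N-k-\textstyle\sum M_j^{-1})\big]\cdot\pair{A,M}\cdot\tau(v)\bx\Sigma\displaystyle\prod_r\mathrm{ev}_r^*\gamma_r\Big).
\end{align*}
Here $p_*$ is defined by localization. Equivalently, push forward to $\VV$, restrict to the zero section, and multiply by $\Sy(\VV^\vee)$.
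\end{definition}

The pairing $\pair{L,Z}^{-1}$ carries the weight $z^{-\deg L}$, so $\Omega_X\in K(S)\{X\}$. Likewise $\Omega_{X^!}\in K(S)\{X^!\}$. We extend $\Omega_X$ linearly to $\gamma_r$ with coefficients in the field $\QQ\{X\}$, and similarly for $X^!$. Both classes commute with base change.

\begin{remark}\label{rmk:opposite}
The two twists come from opposite polarizations, as in \cite{SZ}. Exchanging $\varphi$ and $\psi$ on $X^!$ replaces $M_j$ by $H^!M_j^{-1}$. This puts the second formula in the form of the first, up to a signed line bundle on $S$, and it preserves the window. The results we prove for $\Omega_X$ alone therefore hold for $\Omega_{X^!}$.
\end{remark}

\section{Divisors on nodal curves and local mirror symmetry}\label{s:local}

All pushforwards in this section are along proper flat maps. The base $S$ may be singular, and $R$ need not be a union of sections.

\subsection{Spaces of divisors}

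Let $\Div_d$ parameterize an expansion $C'$ with an effective divisor $D$ of degree $d$ which avoids the nodes and $R$ and meets every bubble. Ordering the points of $D$ gives a space $\widetilde\Div_d$ of curves with $d$ points of infinitesimal weight, in the sense of Hassett \cite{Ha}. Both spaces are proper and flat over $S$.

One can allow several divisors, requiring only that their union meet every bubble. Forgetting a divisor and contracting the empty bubbles shows that this space is obtained by iterating $\Div$, in any order.

\begin{lemma}\label{lem:sym}
For line bundles $H$ and $W$ on $C$, we have an identity of power series in the weight of $W$:
\[
\sum_{d\ge0}p_*\big(\lambda_{-1}[H|_D]\cdot\pair{\OO(D),W}\big)=\Sy[W(1-H)].
\]
\end{lemma}

For a fixed smooth curve, compare \cite[Theorem 1]{OS}.

\begin{proof}
Over $\mathfrak E$, the map $\rho\colon\widetilde\Div_d\to\Div_d$ is an open part of the map $U^d\to\Sym^dU$ for a smooth relative curve $U$. Let $H_m$ be the fiber of $H$ at the $m$th point. Evaluation gives an isomorphism
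\[
\wedge^i[H|_D]\xrightarrow{\ \sim\ }\big(\rho_*\wedge^i(H_1\oplus\dots\oplus H_d)\big)^{\mathfrak S_d}.
\]
Indeed, locally we may take $U=\mathbb A^1$ and $H=\omega_U$. Then $[H|_D]$ is the cotangent bundle of $\Sym^dU$, and the claim is Solomon's theorem that the invariant forms on $\mathbb A^d$ are the forms on $\mathbb A^d/\mathfrak S_d$ \cite{So}.

The contraction $c\colon\widetilde\Div_d\to C^d$ to the fiber power satisfies $Rc_*\OO=\OO$. Both sides are flat over $S$, so it suffices to check this for a versal family. There $c$ is a resolution of singularities. The target is locally a product of affine spaces and normal toric varieties $\{y_1y_1'=\dots=y_ly_l'\}$, so its singularities are rational.

Finally, $\rho^*\pair{\OO(D),W}=W_1\otimes\dots\otimes W_d$. The K\"unneth formula gives
\[
p_*\big(\wedge^i[H|_D]\otimes\pair{\OO(D),W}\big)=\wedge^i[HW]\cdot\Sym^{d-i}[W].
\]
Multiply by $(-1)^i$ and sum over $i$ and $d$.
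\end{proof}

\subsection{The Fourier transform in one variable}\label{ss:fourier}

For a class $\Phi$ on $\bigsqcup\Div_d$, put
\begin{align*}
\int_L^\pm\Phi&=\sum_dp_*\big(\lambda_{-1}([H|_D]^\vee)\,\delta[1-L]\,\Phi\big),\\
\int_M^\pm\Phi&=\sum_dp_*\big(\lambda_{-1}([H^!|_D]^\vee)\,\delta[H^!(1-M^{-1})]\,\Phi\big).
\end{align*}
For the sign $+$ we take $L=\OO(D)$ in the first line and $M=\OO(D)$ in the second. For the sign $-$ we take $L=H(-D)$ and $M=H^!(-D)$. Also put
\begin{align*}
\mm(L)&=\Sy\big([L]+[HL^{-1}]^\vee\big)=\Sy[L-LH^!(-\Sigma-R)],\\
\mm^!(M)&=\Sy\big([M]^\vee+[H^!M^{-1}]\big)=\Sy\big([M-MH(-\Sigma-R)]^\vee\big).
\end{align*}
The second expressions follow from Serre duality and \eqref{eq:HH}. Define a linear operator $\phi$ on polynomials of degree at most one in a variable $y$ by
\[
\phi(1)=1-y/\hbar,\qquad\phi(y)=1-y.
\]
It satisfies $\phi^2=1-\hbar^{-1}$.

\begin{proposition}\label{prop:fourier}
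Let $\tau$ be a polynomial of degree at most one with coefficients in $K(\Sigma)$. For any line bundle $M$, respectively $L$, on $C$,
\begin{align}
\int_L^\pm\pair{L,M}^{-1}\,\tau(x)\bx\Sigma&=\mm^!(M)\cdot(\phi\tau)(v)\bx\Sigma\cdot\rho_\pm(v)\bx R,\label{eq:F1}\\
\int_M^\pm\pair{L,M}\,\tau(v)\bx\Sigma&=\mm(L)\cdot(\phi\tau)(x)\bx\Sigma\cdot\rho^!_\pm(x)\bx R,\label{eq:F2}
\end{align}
as Laurent series in the weight of $M^{\mp1}$, respectively $L^{\pm1}$. Here
\[
\rho_+=1-v,\qquad\rho_-=1-v/\hbar,\qquad\rho_+^!=1-x/\hbar,\qquad\rho^!_-=(1-x)/\hbar.
\]
\end{proposition}

\begin{proof}
Put $\omega_R=\omega_{C/S}(R)$. It agrees with the dualizing sheaf of $C'$ near $D$, so duality on $D$ gives $\delta[1-\OO(D)]=\delta[\omega_R|_D]$. By \eqref{eq:basic}, the factors multiplying $\Phi$ in $\int_L^+$, $\int_L^-$, $\int_M^+$, $\int_M^-$ are, in this order,
\begin{align*}
&\lambda_{-1}[H|_D]\,\pair{\OO(D),\omega_R/H},&&\lambda_{-1}[H|_D]\,\delta[1-H],\\
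&\lambda_{-1}[H^!|_D],&&\lambda_{-1}[H^!|_D]\,\pair{\OO(D),\omega_R/H^!}\,\delta[H^!-1].
\end{align*}
Apply Lemma \ref{lem:sym}, and simplify using \eqref{eq:basic} and $\delta[W(1-H)]=\delta[1-H]\pair{W,H}^{-1}$. We get
\begin{align*}
\int_L^+\pair{L,M}^{-1}&=\Sy\big([M(-R)(1-H)]^\vee\big),&\int_L^-\pair{L,M}^{-1}&=\Sy\big([M(1-H)]^\vee\big),\\
\int_M^+\pair{L,M}&=\Sy[L(1-H^!)],&\int_M^-\pair{L,M}&=(\hbar^{-1})\bx R\,\Sy[L(-R)(1-H^!)].
\end{align*}
For any decomposition $\Sigma+R=\Gamma\sqcup\Gamma'$, the restriction sequences of $\Gamma$ and $\Gamma'$ give
\begin{align*}
\Sy\big([M(-\Gamma)(1-H)]^\vee\big)&=\mm^!(M)\,(1-v)\bx\Gamma(1-v/\hbar)\bx{\Gamma'},\\
\Sy[L(-\Gamma)(1-H^!)]&=\mm(L)\,(1-x)\bx\Gamma(1-x/\hbar)\bx{\Gamma'}.
\end{align*}
Let $\Sigma'\subseteq\Sigma$ be open and closed. Inserting $x\bx{\Sigma'}$ in $\int_L^\pm$ replaces $M$ by $M(-\Sigma')$. Inserting $v\bx{\Sigma'}$ in $\int_M^\pm$ replaces $L$ by $L(-\Sigma')$. This proves the proposition when $\tau=y$ on $\Sigma'$ and $\tau=1$ elsewhere. The general case follows from the binomial formula \eqref{eq:binomial}.
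\end{proof}

\subsection{The local classes}\label{ss:localclass}

Fix $B\in\mathcal B$. Consider the quasimaps to $X$ for which all but the $B$-coordinates vanish identically. Such a quasimap is determined by the divisors $D_i$ of its $B$-coordinates, for $i\in B$. We have $L_i=\OO(D_i)$ or $L_i=H(-D_i)$ according to the sign of $\theta_i^B$. The $L_i$ determine $P$, and hence the other $L_j$. For $j\notin B$, the weight of $L_j$ is $a^{\alpha^j}$ times a power of $\hbar$.

These quasimaps form an open and closed part $\Div^B$ of the fixed locus. The fixed part of \eqref{eq:Tvir} is the tangent class of $\Div^B$ over $S$, and the moving part is
\[
\sum_{j\notin B}[L_j+HL_j^{-1}]-\sum_{i\in B}[H|_{D_i}].
\]
With no insertions along $R$, the contribution of $\Div^B$ to $\Omega_X$ is therefore the \emph{local class}
\begin{equation}\label{eq:local}
\Omega_B(\tau)=\Big(\prod_{i\in B}\int_{L_i}\Big)\ \pair{L,Z}^{-1}\,\tau(x)\bx\Sigma\prod_{j\notin B}\mm(L_j).
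\end{equation}
In the same way, the local class of $X^!$ is
\[
\Omega^!_B(\tau)=\Big(\prod_{j\notin B}\int_{M_j}\Big)\ \pair{A,M}\,\tau(v)\bx\Sigma\prod_{i\in B}\mm^!(M_i).
\]
Here $M_i$ has weight $z^{\beta^i}$ times a power of $\hbar$. Throughout, the sign attached to $i\in B$ is that of $\theta_i^B$, and the sign attached to $j\notin B$ is that of $\xi_j^B$.

Along $R$, the bundles $x_j$ and $v_i$ equal their restrictions to the fixed point $B$. These are monomials in $a,z,\hbar$, and
\[
c_B=\prod_{i\in B}\rho_\pm(v_i|_B)\Big/\prod_{j\notin B}\rho^!_\pm(x_j|_B)
\]
is a unit of $\widehat\QQ$.

\begin{proposition}\label{prop:local}
The local classes lie in $\widehat{K(S)}$, and
\[
\pair{A,Z}\,\Omega_B(\tau)=c_B\bx R\,\Omega^!_B(\tau^!).
\]
\end{proposition}

\begin{proof}
Write $\phi_j$ for $\phi$ acting on the $j$th variable. For each $j\notin B$, use \eqref{eq:F2} on the universal expansion over $\Div^B$ to replace $\mm(L_j)$ by an integral over $M_j$. The expansions agree, because the weight of $L_j^{\pm1}$ is positive exactly when $\pm\xi_j^B>0$. Apart from the factors $\rho^!_\pm$, this turns $\Omega_B(\tau)$ into
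\begin{equation}\label{eq:double}
\Big(\prod_{i\in B}\int_{L_i}\Big)\Big(\prod_{j\notin B}\int_{M_j}\Big)\ \pair{L,Z}^{-1}\prod_{j\notin B}\pair{L_j,M_j}\cdot\Big(\prod_{j\notin B}\phi_j^{-1}\,\tau\Big)\bx\Sigma.
\end{equation}
This is an integral over the space of $N$ divisors on a common expansion. Let $d_i$ and $e_j$ be their degrees. Up to a fixed monomial and powers of $\hbar$, the corresponding term has weight
\[
\prod_{i\in B}z^{\mp d_i\beta^i}\prod_{j\notin B}a^{\pm e_j\alpha^j}.
\]
So \eqref{eq:double} lies in $\widehat{K(S)}$, and we may change the order of integration.

The $M_j$ for $j\notin B$ determine $P^!$, and hence the other $M_i$. Since $\pair{P,P^!}$ is trivial, we have $\pair{A,Z}\pair{L,M}=\pair{L,Z}\pair{A,M}$. Equivalently,
\[
\pair{A,Z}\,\pair{L,Z}^{-1}\prod_{j\notin B}\pair{L_j,M_j}=\pair{A,M}\prod_{i\in B}\pair{L_i,M_i}^{-1}.
\]
Now integrate first over the $L_i$, using \eqref{eq:F1}. The expansions agree again, because the weight of $M_i^{\mp1}$ is positive exactly when $\pm\theta_i^B>0$. We obtain $c_B\bx R$ times the local class of $X^!$ with the insertion
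\[
\prod_{i\in B}\phi_i\prod_{j\notin B}\phi_j^{-1}\,\tau=(1-\hbar^{-1})^{k-N}\phi_1\cdots\phi_N\,\tau=\tau^!.\qedhere
\]
\end{proof}

For smooth curves with $R=\emptyset$, the $\Div^B$ exhaust the fixed locus, and summing over $B$ proves Theorem \ref{intro:mirror}. The rest of the proof deals with nodes and ordinary markings.

\section{A sum over nodes}\label{s:nodes}

\subsection{Cotangent lines}

A point of $R$ has a cotangent line $q$ on $C$ and a cotangent line $\tilde q$ on the expansion. In a local class, the second can be traded for the first.

\begin{lemma}\label{lem:ancestor}
There are series $\kappa_{B,n}\in\QQ[q^{\pm1}]\{X\}$ for $n\in\ZZ$, independent of the family, with the following property. For any locally constant function $n$ on $R$, inserting $(\tilde q^{\,n})\bx R$ in \eqref{eq:local} multiplies $\Omega_B$ by $\kappa_{B,n}\bx R$.
\end{lemma}

\begin{proof}
First consider one section $r$ of $R$. In the stack of expansions at $r$, the locus where $r$ is expanded is a relative normal crossings divisor $\mathfrak D$, and $\tilde q=q(\mathfrak D)$. Let $\iota_l\colon\mathfrak D_l\to\mathfrak D$ parameterize a choice of $l$ nodes of the chain at $r$. The chain orders these nodes, so $\OO_{\mathfrak D}$ has a resolution with terms $\iota_{l*}\OO$. Multiplying $1-q/\tilde q=\OO_{\mathfrak D}$ by a Laurent polynomial, we get
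\begin{equation}\label{eq:telescope}
\tilde q^{\,n}=q^n+\sum_{l\ge1}(-1)^{l-1}\iota_{l*}\Big(\tilde q\,\frac{\tilde q^{\,n}-q^n}{\tilde q-q}\Big).
\end{equation}

Cut the curve at the $l$ chosen nodes. This identifies the preimage of $\mathfrak D_l$ in $\Div^B$ with $\Div^B\times\mathcal P^l$, where $\mathcal P$ parameterizes two-pointed chains of rational curves with divisors $(D_i)_{i\in B}$ whose union meets every component. By the normalization sequence, the integrand of \eqref{eq:local} restricts to the same integrand on $\Div^B$, times a class on each copy of $\mathcal P$. This class depends on the family only through the fibers of $A,Z,H$ at $r$. The line $\tilde q$ comes from the last copy of $\mathcal P$.

Integrating \eqref{eq:telescope} over the $\mathcal P^l$ defines $\kappa_{B,n}$. The sum over $l$ converges because chains have positive degree. For general $R$, apply the same argument to the external power of \eqref{eq:telescope} over $R$.
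\end{proof}

The torus $\TT$ acts trivially on $\tilde q$ over $\Div^B$. So the weights occurring in $\kappa_{B,n}$ satisfy bounds independent of $n$, and the substitution $\tilde q^{\,n}\mapsto\kappa_{B,n}$ makes sense on series.

\subsection{The graph sum}

Let $O=\Gm^2\rtimes\ZZ/2$ act on $\mathcal B\times\mathcal B$ through the exchange of factors, and put $\mathcal N=[(\mathcal B\times\mathcal B)/O]$. A family of nodes with a label in $\mathcal B$ on each branch has a map to $\mathcal N$. The characters $q,q'$ of $\Gm^2$ pull back to the cotangent lines of the branches.

Let $\iota\colon S_m\to S$ parameterize
\begin{itemize}
\item an unordered set $\nu$ of $m$ nodes, and
\item a label in $\mathcal B$ for each connected component of the normalization $\tilde C$ of $C$ at $\nu$.
\end{itemize}
Apart from the labels, $\iota$ is pulled back from a finite unramified map of codimension $m$ between smooth stacks of curves. Gysin pullback gives a class $\OO^\vir_{S_m}$.

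On $\tilde C$, add the $2m$ new points to $R$. Let $\Omega^{\rm loc}(\tilde C;\tau)$ be the product over $B$ of the local class $\Omega_B(\tau)$ of the part of $\tilde C$ labeled $B$.

\begin{proposition}\label{prop:graph}
There are a class $E\in K(\mathcal N)\{X\}$ and linear maps
\[
\Pi_B\colon K(X)\otimes\QQ\{X\}\to\QQ[q^{\pm1}]\{X\},\qquad\Pi_B(\gamma)=\gamma|_B+(\text{terms of positive degree}),
\]
such that for every family
\begin{equation}\label{eq:graph}
\Omega_X(\tau;\gamma)=\sum_{m\ge0}\iota_*\Big(\OO^\vir_{S_m}\cdot\Omega^{\rm loc}(\tilde C;\tau)\cdot E\bx\nu\cdot\prod_{r}\Pi_{B(r)}(\gamma_r)\Big).
\end{equation}
Here $B(r)$ is the label of the component containing the section $r$ of $R$.
\end{proposition}

\begin{proof}
We apply virtual localization for $\TT$.

\emph{The fixed locus.} A fixed quasimap sends each component of $C$ to a fixed point of $X$, away from its base points. Call a bubble \emph{moving} if it is not sent to a point. A finite cover of $\TT$ acts on $C'$. It rotates the moving bubbles nontrivially, because $X^\TT$ is finite, and it acts trivially on the other components. So a node between a moving bubble and a component which is not moving has a smoothing line of nontrivial weight. Such a node persists on its whole component of the fixed locus.

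Let $\nu$ be the set of nodes of $C$ whose chains contain a moving bubble. From each such chain, cut out the subchain running from the first moving bubble to the last. If the chain at $r\in R$ contains a moving bubble, cut out the subchain running from the first moving bubble to $r$. What remains is an expansion of $\tilde C$, and each of its connected components is a point of some $\Div^B$.

The pieces cut out at $\nu$ lie in the stack $\mathcal K$ of fixed two-pointed genus zero stable quasimaps whose first and last components are moving. This stack is proper in each degree. It does not depend on the family, apart from twisting by the fibers of $A,Z,H$ at the node. Reversal of chains and evaluation at the two ends give a map $[\mathcal K/O]\to\mathcal N$. The pieces cut out at $R$ lie in a similar stack. Gluing reverses the cuts. Hence the fixed locus is the disjoint union over $m$ of the fiber products, over $S_m$, of the spaces of divisors on $\tilde C$ with these stacks of chains.

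\emph{The contributions.} Consider a node in $\nu$ with labels $B,B'$. Let $N_0$ be its smoothing line in $C$, and $N_1,N_2$ the smoothing lines of the two nodes at which we cut. By the normalization sequence, \eqref{eq:Tvir} is the corresponding class for $\tilde C$ over $S_m$ plus, for each such node,
\[
T^\vir_{\rm chain}-T_BX-T_{B'}X+N_1+N_2-N_0.
\]
Here $T^\vir_{\rm chain}$ is the virtual tangent class of the space of two-pointed quasimaps. The decomposition comes from exact triangles of obstruction theories, as in \cite{GP}.

Its fixed parts are $T^\vir_{\mathcal K}$ and $-N_0$. They produce $\OO^\vir_{\mathcal K}$ and $\OO^\vir_{S_m}$. The twists in Definition \ref{def:Omega} factor over the pieces in the same way. The only factors which couple a chain to the rest of the curve are $\Sy(N_1^\vee)$ and $\Sy(N_2^\vee)$. They are series in the cotangent lines $\tilde q,\tilde q'$ of the expansion of $\tilde C$.

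Pushing the factors attached to one node forward along $[\mathcal K/O]\to\mathcal N$ gives a universal class $\tilde E(\tilde q,\tilde q')\in K(\mathcal N)\{X\}$. By the K\"unneth formula, the nodes of $\nu$ together contribute $\tilde E\bx\nu$. Likewise, a point $r$ contributes $\gamma_r|_{B(r)}$ plus a universal series in $\tilde q$ of positive degree, linear in $\gamma_r$.

It remains to replace $\tilde q^{\,n}$ by $\kappa_{B,n}$ at every point. Lemma \ref{lem:ancestor} allows this even when points are permuted. Indeed, if a finite group $W$ permutes the factors of a torus, every representation of their semidirect product is a sum of representations induced from a monomial tensored with a representation of its stabilizer in $W$. The substitution commutes with external powers, and it defines $E$ and $\Pi_B$.
\end{proof}

\begin{remark}\label{rmk:BO}
Formula \eqref{eq:graph} also holds over $B\Gm$, $B\Gm^2$ and $BO$. Every term commutes with base change, and a class on these stacks is determined by its pullbacks to $\PP^n$, $(\PP^n)^2$ and $[(\PP^n)^2/(\ZZ/2)]$ for all $n$.
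\end{remark}

\section{Rigidity and the mirror theorem}\label{s:rigid}

\subsection{Two test curves}

Let $C_1=\PP^1$, with one light marking $s$ and one ordinary marking $r$, viewed as a family over $B\Gm$. Let $C_2$ consist of two copies of $C_1$ glued at the points $r$. It has one node and two light markings, and it is a family over $BO$.

On both curves take $A,Z,H$ to be trivial apart from their $\TT$-weights. Then $\pair{A,Z}=1$. The bundle $H^!$ is trivial too, except that the exchange of the components of $C_2$ acts on it by $-1$.

\begin{proposition}\label{prop:rigid}
Let $\Gm$, with character $u$, act on $C_1$ or $C_2$ so that the cotangent lines at the light markings are positive powers of $u$. If the light insertions lie in $\mathcal W$, then $\Omega_X$ and $\Omega_{X^!}$ are independent of $u$. If the two weights and the two insertions on $C_2$ are equal, this holds $\ZZ/2$-equivariantly.
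\end{proposition}

\begin{proof}
By Remark \ref{rmk:opposite}, it suffices to treat $X$, allowing $\ZZ/2$ to act on $A,Z,H$ by signs. Take $V_F=H^0(F)$, so that $\Gm$ acts trivially on $\VV$. The pushforward from $Q_d$ to $\VV$ is then a Laurent polynomial in $u$. We compute it by localization for $\Gm$, and show that each contribution is regular at $u=0$ and at $u=\infty$.

On a component of $C_1$ or $C_2$, a fixed quasimap is constant away from the light marking $s$. So $L_j=y_j\otimes\OO(d_js)$ there, for a line bundle $y_j$ on the fixed locus of $u$-weight zero. Let $w$ be the weight of the cotangent line at $s$. Then $x_j=y_jw^{-d_j}$.

The normal bundle and the twist contribute the $u$-dependent part of $\prod_j\mm(L_j)$. Up to factors independent of $u$, the $j$th term is
\[
\prod_{m=1}^{d_j}\frac{1-y_jw^{1-m}/\hbar}{1-y_jw^{-m}}\quad(d_j\ge0),\qquad
\prod_{m=1}^{-d_j}\frac{1-y_jw^{m-1}}{1-y_jw^{m}/\hbar}\quad(d_j<0).
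\]
The first product is regular at $\infty$ and behaves like $w^{d_j}$ at $0$. The second is regular at $0$ and behaves like $w^{d_j}$ at $\infty$. Both therefore remain regular at $0$ and $\infty$ after multiplication by $1$ or by $x_j$. This is where the window is used.

The group acts trivially on the bubbles, since a stable quasimap on a bubble has finitely many automorphisms. The only other factor depending on $u$ comes from $T_{\mathfrak E/S}$. It equals $1$ if there are no bubbles. Otherwise it equals
\[
\frac1{1-q\ell}\ \text{ on }C_1,\qquad\frac{1-qq'}{(1-q\ell)(1-q'\ell')}\ \text{ on }C_2,
\]
where $q,q'$ are negative powers of $u$ and $\ell,\ell'$ are cotangent lines of the chain. These factors are regular at $0$ and $\infty$. In the last case of the proposition, the whole argument is $\ZZ/2$-equivariant.
\end{proof}

\subsection{The window separates the fixed points}

For $B\in\mathcal B$, put
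\[
\tau_B=\prod_{\theta_i^B>0}x_i\ \prod_{\xi_j^B>0}(1-x_j)\ \prod_{\xi_j^B<0}(1-x_j/\hbar)\ \in\mathcal W.
\]
These polynomials are modeled on $K$-theoretic stable envelopes; compare \cite{AO2}. Let $I(q)$ be the square matrix of local classes of $C_1$,
\[
I_{BB'}(q)=\Omega_{B'}(C_1;\tau_B).
\]

\begin{lemma}\label{lem:invertible}
The matrix $I(q)$ is invertible over $\widehat{\QQ[q^{\pm1}]}$.
\end{lemma}

\begin{proof}
View $\mathcal W$ as the space of sections of $\OO(1,\dots,1)$ on $(\PP^1)^N$. Let $e_B\in(\PP^1)^N$ be the point whose $j$th coordinate is
\[
1,\ \hbar,\ 0,\ \infty\qquad\text{according as}\qquad\theta_j^B>0,\ \ \theta_j^B<0,\ \ \xi_j^B>0,\ \ \xi_j^B<0.
\]
Evaluation at $\infty$ means taking the coefficient of $x_j$.

Consider \eqref{eq:local} for the basis $B'$. In genus zero, $\mm(L_j)=\Sy(V)$ for a class $V$ of rank two and of $a$-weight $a^{\alpha^j}$. Its expansion starts with $1$ if $\xi_j^{B'}>0$, and in weight $a^{-2\alpha^j}$ if $\xi_j^{B'}<0$. Multiply the column $B'$ by the product of the $a^{\alpha^j}$ with $\xi_j^{B'}<0$. Now all terms $a^\alpha z^{-\beta}$ of the matrix have $\xi\cdot\alpha\ge0$ and $\theta\cdot\beta\ge0$. The term with $\alpha=\beta=0$ comes from the empty divisors, and it is a power of $\hbar$ times $\tau_B(e_{B'})$. So it suffices to show that the matrix $\tau_B(e_{B'})$ is invertible.

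Its diagonal entries are $\pm$ powers of $\hbar$. Let $B\neq B'$. The vectors $\theta^B-\theta^{B'}\in\Lambda^\perp_\RR$ and $\xi^B-\xi^{B'}\in\Lambda_\RR$ are orthogonal, and $\theta^B\cdot\xi^B=\theta^{B'}\cdot\xi^{B'}=0$. Hence
\[
\sum_{i\in B\setminus B'}\theta_i^B\xi_i^{B'}+\sum_{j\in B'\setminus B}\theta_j^{B'}\xi_j^B=0.
\]
All the terms are nonzero, so one of them is positive. At that index, the factor of $\tau_B$ is $x_i$, $1$, $1-x_j$ or $1-x_j/\hbar$, and the coordinate of $e_{B'}$ is respectively $0$, $\infty$, $1$ or $\hbar$. Thus $\tau_B(e_{B'})=0$.
\end{proof}

Put $I^!_{BB'}(q)=\Omega^!_{B'}(C_1;\tau_B^!)$, and let $c$ be the diagonal matrix with entries $c_B$. Proposition \ref{prop:local} gives
\begin{equation}\label{eq:Ic}
I(q)=I^!(q)\,c.
\end{equation}

\subsection{Edges and legs}

Write $E^!$ and $\Pi_B^!$ for the terms of Proposition \ref{prop:graph} for $X^!$.

\begin{proposition}\label{prop:edge}
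The classes $E$ and $E^!$ lie in $\widehat{K(\mathcal N)}$, and $E^!=c\bx2\cdot E$.
\end{proposition}

\begin{proof}
A class on $\mathcal N$ is determined by its characters. These are of two kinds. For each pair $(B,B')$ there is a character $E_{BB'}(q,q')$ of $\Gm^2$. For each $B$ there is also the trace $E_B^\sigma(q)$, at the point $(B,B)$, of an element $\sigma_q\in O\setminus\Gm^2$ with square $(q,q)$. Up to conjugation, $\sigma_q$ is the exchange composed with an element of the diagonal $\Gm$.

Apply \eqref{eq:graph} to $C_2$ over $B\Gm^2$, with the insertions $\tau_B$ and $\tau_{B'}$. The term $m=0$ is
\[
\Xi_{BB'}(q,q')=\sum_{B''}\Omega_{B''}(C_2;\tau_B,\tau_{B'}).
\]
The node persists over the whole base, so $\OO^\vir_{S_1}=1-qq'$. In matrix notation, the formula reads
\[
\Omega_X(C_2)=\Xi(q,q')+(1-qq')\,I(q)\,E(q,q')\,I(q')^{\mathsf t}.
\]
By Proposition \ref{prop:rigid}, the left side is constant along a Zariski dense family of one-parameter subgroups of $\Gm^2$. It is therefore equal to its value at $q=q'=1$, which is $\Xi(1,1)$. Thus
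\begin{equation}\label{eq:edge}
E(q,q')=I(q)^{-1}\,\frac{\Xi(1,1)-\Xi(q,q')}{1-qq'}\,\big(I(q')^{\mathsf t}\big)^{-1}.
\end{equation}

Next apply \eqref{eq:graph} over $BO$, with the insertion $\tau_B$ at both light markings, and take the trace of $\sigma_q$. Write $\Xi_B^\sigma(q)$ for the trace on the term $m=0$. In the term $m=1$, only equal labels contribute, and $\sigma_q$ acts on the product of the two cotangent lines by $q$. Let $\Psi$ be the ring homomorphism which squares $a$, $z$ and $\hbar$ and fixes $q$. By \eqref{eq:trace}, the trace of $\sigma_q$ on $I_{BB'}\bx2$ is $\Psi(I_{BB'})(q)$. The equivariant part of Proposition \ref{prop:rigid} gives, as before,
\begin{equation}\label{eq:edgetw}
E^\sigma(q)=\Psi(I)(q)^{-1}\,\frac{\Xi^\sigma(1)-\Xi^\sigma(q)}{1-q}.
\end{equation}

The right sides of \eqref{eq:edge} and \eqref{eq:edgetw} involve only local classes. So $E\in\widehat{K(\mathcal N)}$, by Proposition \ref{prop:local} and Lemma \ref{lem:invertible}. The same formulas hold for $X^!$ with the insertions $\tau_B^!$. The curve $C_2$ has $R=\emptyset$, so Proposition \ref{prop:local} shows that $\Xi$ and $\Xi^\sigma$ are the same for $X$ and $X^!$. By \eqref{eq:Ic},
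\[
E^!_{BB'}=c_B\,c_{B'}\,E_{BB'},\qquad E_B^{!\,\sigma}=\Psi(c_B)\,E_B^\sigma .
\]
These are the characters of $c\bx2\cdot E$.
\end{proof}

Now apply \eqref{eq:graph} to $C_1$. It gives
\[
\big(\Omega_X(C_1;\tau_B;\gamma)\big)_B=I(q)\,\big(\Pi_B(\gamma)\big)_B.
\]
Identify $K(X)\otimes\QQ\{X\}$ with $\QQ\{X\}^{\mathcal B}$ by restriction to the fixed points. Then $\Pi$ is the identity plus terms of positive degree, so $I\,\Pi$ is invertible. It is independent of $q$ by Proposition \ref{prop:rigid}. The same holds for $X^!$. This justifies the following definition.

\begin{definition}\label{def:gamma}
Let $\{\gamma_B\}$ and $\{\gamma^!_B\}$ be the bases of $K(X)\otimes\QQ\{X\}$ and $K(X^!)\otimes\QQ\{X^!\}$ for which the matrices
\[
\Omega_X(C_1;\tau_B;\gamma_{B'})\qquad\text{and}\qquad\Omega_{X^!}(C_1;\tau^!_B;\gamma^!_{B'})
\]
are the identity.
\end{definition}

In these bases, the matrices of $\Pi$ and $\Pi^!$ are the inverses of $I$ and $I^!$. They have entries in $\widehat{\QQ[q^{\pm1}]}$, and \eqref{eq:Ic} gives
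\begin{equation}\label{eq:leg}
\Pi_B^!(\gamma^!_{B'})=c_B\,\Pi_B(\gamma_{B'}).
\end{equation}

\begin{theorem}\label{thm:mirror}
In Situation \ref{sit}, let $R$ be a union of $n$ sections and let $\tau\colon\Sigma\to\mathcal W$ be locally constant. Then
\[
\pair{A,Z}\cdot\Omega_X(\tau;\gamma_{B_1},\dots,\gamma_{B_n})=\Omega_{X^!}(\tau^!;\gamma^!_{B_1},\dots,\gamma^!_{B_n})\qquad\in\widehat{K(S)}.
\]
\end{theorem}

\begin{proof}
Compare the formulas \eqref{eq:graph} for $X$ and $X^!$. They involve the same stacks $S_m$, and all their factors lie in the rings $\widehat K$. The pairing $\pair{A,Z}$ is unchanged by normalization at nodes. By Proposition \ref{prop:local}, the class $\pair{A,Z}\,\Omega^{\rm loc}(\tilde C;\tau)$ equals its counterpart for $X^!$ and $\tau^!$, multiplied by
\[
(c\bx2)\bx\nu\cdot\prod_r c_{B(r)}.
\]
By Proposition \ref{prop:edge} and \eqref{eq:leg}, these factors turn the edge and leg terms of $X$ into those of $X^!$. The two sums agree term by term.
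\end{proof}

\section{The double ramification class as a residue}

In this section $\Sigma=R=\emptyset$.

\subsection{Rationality}

If $V$ is a vector bundle on $S$ of weight $w\neq1$, then $\lambda_{-1}(V)$ divides a power of $1-w^e$ for some $e>0$. Indeed, by the splitting principle we may assume that $V=w\ell$ for a line bundle $\ell$. Some power $\ell^e$ descends to the coarse space, so $1-\ell^e$ is nilpotent. Thus $\Sy(V)$ is a rational function of $w$ whose poles in $\CC^*$ are roots of unity.

\begin{theorem}\label{thm:rational}
For a sufficiently divisible $e>0$, the product of $\Omega_X$ with
\[
\Big((1-\hbar^e)\prod_\alpha\big(1-(a^\alpha\hbar^{n(\alpha)})^e\big)\prod_\beta\big(1-(z^\beta\hbar^{-n(\beta)})^e\big)\Big)^e
\]
is a Laurent polynomial in $a,z,\hbar$ over $K(S)$, independent of $\theta$ and $\xi$. Here $\alpha$ runs over the circuits of $\Lambda^\perp$ and $\beta$ over the circuits of $\Lambda$.
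\end{theorem}

\begin{proof}
Put $\Delta=\lambda_{-1}(\VV^\vee)$ and $\Delta^!=\lambda_{-1}(\VV^{!\,\vee})$. They do not depend on $\theta$, on $\xi$ or on the degree. By Theorem \ref{thm:mirror}, we may define
\[
\Theta=\Delta^!\cdot\big(\Delta\,\Omega_X\big)=\pair{A,Z}^{-1}\Delta\cdot\big(\Delta^!\,\Omega_{X^!}\big)\in\widehat{K(S)}.
\]
By Definition \ref{def:Omega}, each coefficient of $\Delta\,\Omega_X$ in $z$ is a Laurent polynomial in $a$ and $\hbar$ which does not depend on $\xi$. So the formal sum $\Theta$ is independent of $\xi$. The second expression shows in the same way that it is independent of $\theta$.

The exponents of $a$ in $\Theta$ thus form a set which is both $\xi$-bounded and $(-\xi)$-bounded. Such a set is finite. The same holds for the exponents of $z$, so $\Theta$ is a Laurent polynomial. Finally, $\Delta\Delta^!$ divides the displayed product.
\end{proof}

\subsection{Residues}

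Represent $R\pi_*F$ by a map of vector bundles $V\to V'$. The operator of \cite[Definition 1.5]{ACHHHL} is
\[
\tilde G([F])=1-\det V\cdot\Big(\text{coefficient of }u^{\rk V}\text{ in }\frac{\lambda_u(V'^\vee)}{\lambda_{1/u}(V)}\Big).
\]
For small $F$ we write $\DR(F)=\tilde G([F])$. When $(C,F)$ is pulled back from a compactified Jacobian along the lifted Abel--Jacobi section, this is the $K$-theoretic logarithmic double ramification class \cite[Theorem 1.8]{ACHHHL}.

\begin{lemma}\label{lem:G}
We have $\Res\,\Sy([tF]^\vee)=\tilde G([F])$.
\end{lemma}

A closely related computation appears in \cite[\S5]{ACHHHL}.

\begin{proof}
Put $u=-1/t$, so that the function is $\lambda_u(V'^\vee)/\lambda_u(V^\vee)$. By the residue theorem, $\Res$ is its constant term at $t=\infty$ minus its constant term at $t=0$. The first is $1$. To compute the second, use $\lambda_u(V^\vee)=u^{\rk V}(\det V)^{-1}\lambda_{1/u}(V)$.
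\end{proof}

\begin{situation}\label{sit:circuit}
Let $\beta$ be a circuit of $\Lambda$ with support $J$, and choose $j_0\in J$. Assume that $\beta_j=1$ for all $j\in J$. For $j\in J\setminus\{j_0\}$, take $Z_j=\OO$ and set $z_j=1$. Write $t=z_{j_0}$ and $Z_{j_0}=tF$. Let $\Lambda'$ be the image of $\Lambda$ in $\ZZ^{J^c}$, which is again unimodular. Let $X'$ be its hypertoric variety, equipped with $H$ and the $A_j,Z_j$ for $j\notin J$.
\end{situation}

These normalizations lose nothing. Exchanging $\varphi_j$ and $\psi_j$ changes the sign of $\beta_j$, and it replaces $(A_j,Z_j)$ by $(HA_j^{-1},H^!Z_j^{-1})$. Twisting $Z$ by a torsor for $\Lambda^\perp\otimes\Gm$ trivializes the $Z_j$ with $j\in J\setminus\{j_0\}$. By \eqref{eq:basic}, both operations only multiply $\Omega_X$ by a signed line bundle on $S$.

\begin{theorem}\label{thm:residue}
In Situation \ref{sit:circuit}, suppose that $F$ is small. Then
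\[
\Res\,\Omega_X=\DR(F)\cdot\lambda_{-1}([H]^\vee)\cdot\Omega_{X'}.
\]
\end{theorem}

\begin{proof}
The class $\Omega_{X'}$ does not involve $t$, and $\Sy[H^!]=\lambda_{-1}([H]^\vee)$ by Serre duality. By Lemma \ref{lem:G}, it suffices to show that
\begin{equation}\label{eq:difference}
\Omega_X-\Sy([tF]^\vee)\cdot\Sy[H^!]\cdot\Omega_{X'}
\end{equation}
is regular when $t$ is a root of unity. The denominators which involve $t$ do not involve $a$, so we may check this for each coefficient in $a$.

By Theorem \ref{thm:mirror}, $\Omega_X$ is the pushforward from $Q^!=\bigsqcup Q_d^!$ of the class in Definition \ref{def:Omega}, with $\pair{A,M}$ replaced by $\pair{A,P^!}$. Let $Q'^{\,!}$ be the corresponding space for $X'$. Let $Y$ be its fiber product over $S$ with the derived space of sections of $tF\oplus H^!$. The second term of \eqref{eq:difference} is the pushforward from $Y$ of the product of the two virtual classes, twisted as for $X'$ and multiplied by $\delta[H^!]^{-1}$. The coefficients in $a$ correspond to the degrees of the quasimaps.

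\emph{A common open substack.} On $X^!$, consider the invariant $f=\prod_{j\in J}\varphi_j$. It is a section of $tF$. Since $F$ is small, a quasimap with $f\neq0$ lands entirely in the locus where all $\varphi_j$ with $j\in J$ are invertible.

On that locus we can use the gauge group to set $\varphi_j=1$ for $j\in J\setminus\{j_0\}$. By unimodularity, the remaining group is the torus with cocharacter lattice $\Lambda^\perp\cap\ZZ^{J^c}=\Lambda'^\perp$. The moment map equation is $(\varphi_j\psi_j)_j\in\Lambda_\CC$. Since $\beta$ is a circuit, projection to the coordinates $J^c\cup\{j_0\}$ identifies $\Lambda_\CC$ with $\Lambda'_\CC\times\CC$. So this open part of the quotient stack is
\[
\Gm\times\mathbb A^1\times(\text{the quotient stack of }X'^{\,!}),
\]
where the first two coordinates are $f$ and $\varphi_{j_0}\psi_{j_0}$.

The stable loci correspond. Indeed, a cocharacter in $\Lambda^\perp$ which has a limit at such a point is nonnegative on $J$. It is orthogonal to $\beta$, so it vanishes on $J$.

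Therefore the open substacks $\{f\ne0\}$ of $Q^!$ and $Y$ are isomorphic, together with their obstruction theories. The bundles $M_j$ and $P_j^!$ are trivial there for $j\in J$, and the gauge group has lost $|J|-1$ dimensions. So the twist for $X^!$ is the twist for $X'^{\,!}$ times $\delta[H^!]^{-1}$. The two classes thus agree on $\{f\neq0\}$.

\emph{The complement contributes no pole.} Grade by the cocharacter which gives degree $0$ to $t$, degree $1$ to $z_j$ for $j\notin J$, and degree $2$ to $H^!$. Then $\varphi_j$ has degree $0$ for $j\in J$, and all other coordinates have positive degree. So every generating invariant except $f$ has positive degree.

In each degree of quasimaps, both $Q^!$ and $Y$ are therefore proper over a positively graded vector bundle on the total space of $V_{tF}$. Hence the direct images of coherent sheaves on $V_{tF}$ have coherent graded pieces. In each piece, our two classes agree away from the zero section. By the localization sequence, they differ by a class on the zero section, whose character is a Laurent polynomial.

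Now take a coefficient of \eqref{eq:difference} in $a$, and multiply it by its denominators of nonzero degree. The product has finitely many graded pieces, and each is a Laurent polynomial. So the product is a Laurent polynomial. Those denominators are generically nonzero along $t=\zeta$, which proves the claim.
\end{proof}

\begin{example}
Let $\Lambda=\ZZ\cdot(1,\dots,1)$, so that $X=T^*\PP^{N-1}$ and $\Omega_{X'}=1$. Take $C$ connected and $H$ trivial, and let $\mathbb E$ be the Hodge bundle. For small $F$ and any $A$,
\[
\DR(F)=\frac{\lambda_{-1}(\hbar^{-1}\mathbb E)}{1-\hbar^{-1}}\cdot\Res\,\Omega_{T^*\PP^{N-1}}.
\]
As a check, take $C=\PP^1$, trivial bundles and $\sum\theta_j>0$. For $d\ge1$ we have $Q_d=\PP^{N(d+1)-1}$ and $\OO^\vir=(1-\hbar^{-1})\prod_j(1-a_j\OO(1)/\hbar)^{d-1}$. The twist is the canonical bundle times $(-1)^{\dim Q_d}$, so $Q_d$ contributes $(1-\hbar^{-1})t^{-d}$. The residue is $1-\hbar^{-1}$, and we recover $\DR=1$.
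\end{example}

\begin{remark}
Theorem \ref{thm:residue} can be iterated. Let $X$ be a product of $r$ cotangent bundles of projective spaces, with small line bundles $F_1,\dots,F_r$. The $r$-fold residue of $\Omega_X$ is $\lambda_{-1}([H]^\vee)^r\prod\DR(F_i)$. By the product formula of \cite{ACHHHL}, the last factor is the double ramification class of rank $r$.
\end{remark}

\appendix

\section{Background on external powers}\label{app}

Let $\Gamma\to S$ be finite \'etale, and represent $V\in K(\Gamma)$ by a $\ZZ/2$-graded vector bundle. \'Etale locally on $S$, form the tensor product of $V$ over the points of a fiber. These products descend to $S$ by the Koszul sign rule, and the class $V\bx\Gamma$ depends only on the class of $V$ \cite{At,Jo}. The operation is polynomial, so it extends to rational coefficients and to our rings of series. It is multiplicative in $V$, and
\begin{equation}\label{eq:binomial}
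(V+W)\bx\Gamma=\sum_{\Gamma=\Gamma'\sqcup\Gamma''}V\bx{\Gamma'}\,W\bx{\Gamma''}.
\end{equation}
Here the sum means pushforward from the finite \'etale cover of $S$ parameterizing decompositions.

For a line bundle $\ell$ on $\Gamma$, the class $\ell\bx\Gamma$ is the norm of $\ell$, and $(1-\ell)\bx\Gamma$ is $\lambda_{-1}$ of its direct image. The same construction applies to a coherent sheaf on a stack over $\Gamma$, and the K\"unneth formula says that it commutes with proper pushforward.

If $V$ is a virtual representation of a group $\mathsf G$, then $V\bx2$ is a virtual representation of $\mathsf G^2\rtimes\ZZ/2$. Writing $\sigma$ for the exchange,
\begin{equation}\label{eq:trace}
\mathrm{tr}\big((g_1,g_2)\sigma,\ V\bx2\big)=\mathrm{tr}(g_1g_2,\ V).
\end{equation}

\end{document}
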